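\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[title]{appendix}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}

\begin{document}

\title{Grad's infinitely strong shock wave for the hard-sphere Boltzmann equation via globally hyperbolic moment models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper applies the moment method by operator projection to the shock structure problem for the hard-sphere Boltzmann equation at infinite Mach number. Grad suggested in 1969 that the limiting profile exists and consists of a Dirac mass at the upstream velocity $v_0$ and a regular part. We construct such a profile. We also prove that every sequence of axisymmetric shock profiles with Mach numbers tending to infinity has a subsequence which, after translations, converges to one, uniformly in space. The weight of the Dirac mass decreases strictly from one to zero. The regular part decays exponentially upstream and has a singularity of the exact order $|v-v_0|^{-1}$. The construction rests on half-range moment systems of arbitrary order, which are globally hyperbolic and have no vanishing characteristic speed. Since the entropy production diverges with the Mach number, the limits are controlled by new a priori estimates in which the entropy does not appear.
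\end{abstract}

\section{Introduction}
\label{sec:intro}

The kinetic study of strong shock waves started in 1951, when Mott-Smith \cite{MS} approximated the distribution inside the shock by a sum of two Maxwellians. One year later Grad \cite{Grad52} computed the profile from his thirteen-moment equations and found that it breaks down at the Mach number $1.65$. Such a barrier is typical of hyperbolic moment systems, whose smooth profiles cannot travel faster than the largest characteristic speed \cite{BR}.

In 1969 Grad \cite{Grad69} turned to the limit of infinite Mach number, in which the upstream gas is a cold beam with a single velocity $v_0$. He suggested that, for molecules with a finite cross section, the shock profile has a limit of the form
\begin{equation}\label{eq:grad}
f(x,dv)=\alpha(x)\,\delta_{v_0}(dv)+g(x,v)\,dv .
\end{equation}
This conjecture became the basis of later computations for hard spheres. The Monte Carlo simulation of Cercignani, Frezzotti and Grosfils \cite{CFG} indicated that $g$ itself is singular at $v_0$. Takata, Aoki and Cercignani \cite{TAC} studied that singularity numerically with a partly modelled collision term. To our knowledge, neither the existence of a solution \eqref{eq:grad} nor its relation to shocks of finite strength has been proved.

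The published existence theorems for the Boltzmann equation concern weak shocks. These were constructed in \cite{NT,CN}, their positivity was proved in \cite{LY}, and sharper estimates were obtained in \cite{MZ}. Recent extensions treat the Landau equation \cite{ABN}, long-range potentials \cite{Wy} and mixtures \cite{DLZ}. For discrete velocity models see e.g.\ \cite{BIU}, and for a discussion of the large-amplitude problem see \cite{PZ}.

Even when profiles are available at every finite Mach number, Grad's problem has difficulties of its own. The conserved fluxes do not control the density, because they do not see particles that move slowly across the shock. For steady problems with large data this is usually remedied by the entropy production, as in the work of Arkeryd and Nouri \cite{AN}. But the entropy produced by a shock of Mach number $\mathrm{Ma}$ grows like $3\log\mathrm{Ma}$, and it is infinite in the limit. Moreover, the collision frequency of the upstream state vanishes at $v_0$, and weak convergence alone does not show that an atom survives inside the shock.

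Our construction uses the model reduction by operator projection of Fan, Koellermeier, Li, Li and Torrilhon \cite{FKLLT}, which Kuang and Tang \cite{KT} used for the special relativistic Boltzmann equation. They projected the equation onto a state-dependent weighted space spanned by two families of orthogonal polynomials. The resulting systems are hyperbolic at every state, and their characteristic speeds inherit the bound on the particle velocity. We use separate polynomials for particles moving downstream and upstream, with normal velocities bounded away from zero. A similar bound then keeps all characteristic speeds away from zero, so that the steady moment system is a regular ordinary differential equation at any shock strength. With our choice of weight the model is an entropy closure \cite{Lev} of half-moment type \cite{DK}. Its connecting orbits are found with the Conley index, a classical tool for shock structure \cite{Con,Smo}.

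The aim of this paper is to prove Grad's conjecture for hard spheres, with convergence understood along subsequences. Theorem \ref{thm:main} gives the existence of a profile \eqref{eq:grad}, the convergence to such profiles, and the bound
\[
g(x,v)\le C_k\min\{1,e^{\kappa x}\}\,|v-v_0|^{-1}(1+|v|)^{-k},
\]
in which the order of the singularity is sharp. The main new estimate is a density bound that does not use the entropy. It expresses that fast particles would scatter a cold dense layer more quickly than the layer can be resupplied.

Section \ref{sec:pre} fixes the notation. Section \ref{sec:est} gives the estimates that are uniform in the Mach number, and Section \ref{sec:prop} classifies the steady solutions. Section \ref{sec:mom} derives the moment systems and finds their connecting orbits. Section \ref{sec:main} states the main theorem, and Section \ref{sec:con} contains the conclusions. The proofs for Sections \ref{sec:pre}--\ref{sec:main} are collected in Appendices \ref{app:pre}--\ref{app:main}.

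\section{Preliminaries and notations}
\label{sec:pre}

Write $v=(\xi,w)\in\R\times\R^2$ and $v_0=(1,0,0)$. A measure is \emph{axisymmetric} if it is invariant under rotations of $w$. The total variation norm is denoted by $\|\cdot\|$, and weak convergence refers to bounded continuous test functions. The velocities after a collision are
\[
v'=\frac{v+v_*}{2}+\frac{|v-v_*|}{2}\sigma,\qquad v'_*=v+v_*-v',
\]
and $d\sigma$ is the uniform probability measure on the unit sphere. For nonnegative measures $f,h$ define the symmetric gain term and the collision frequency by
\[
\int\phi\,dQ^+(f,h)=\iiint|v-v_*|\phi(v')\,d\sigma\,df(v)\,dh(v_*),\qquad
\nu(v)=\int|v-v_*|\,df(v_*).
\]
We abbreviate $Q^+=Q^+(f,f)$, $m_k=\int|v|^kdf$ and $\rho=m_0$. In the frame of the shock, the hard-sphere Boltzmann equation reads
\begin{equation}\label{eq:B}
\xi\,\partial_xf=Q(f):=Q^+-\nu f,\qquad x\in\R .
\end{equation}
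The fluxes of mass, momentum and energy are constant. By a choice of units they become
\begin{equation}\label{eq:flux}
\int\xi\,df=1,\qquad\int\xi^2df=1,\qquad\int\xi|v|^2df=E .
\end{equation}

A Maxwellian $\rho(2\pi\theta)^{-3/2}\exp(-|v-uv_0|^2/2\theta)$ satisfies \eqref{eq:flux} if and only if
\[
0<u<1,\qquad \rho=1/u,\qquad\theta=u(1-u),\qquad E=5u-4u^2 .
\]
For $1<E<25/16$ there are two of them, the upstream state $M_-$ and the downstream state $M_+$, with
\[
u_\mp=\frac{5\pm\sqrt{25-16E}}{8},\qquad \rho_-<\frac85<\rho_+,\qquad
\mathrm{Ma}^2=\frac{3u_-}{5(1-u_-)} .
\]
There is one for $E=25/16$ and none for $E>25/16$. The limit $\mathrm{Ma}\to\infty$ is the limit $E\downarrow1$. At $E=1$ the only Maxwellian is $M_+$, with $(\rho,u,\theta)=(4,\frac14,\frac3{16})$, and we set $M_-=\delta_{v_0}$.

\begin{definition}\label{def:S}
For $1\le E\le2$, let $\cS_E$ be the set of weakly continuous maps $x\mapsto f(x)$ from $\R$ to the nonnegative axisymmetric measures which satisfy \eqref{eq:flux}, $\sup_xm_k(x)<\infty$ for all $k\ge0$, and
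\[
\xi f(b)-\xi f(a)=\int_a^bQ(f(x))\,dx\qquad\text{for all }a<b .
\]
Put $\cS=\bigcup_{1\le E\le2}\cS_E$. For $1\le E<25/16$, a \emph{shock profile} is an $f\in\cS_E$ that converges weakly to $M_\pm$ as $x\to\pm\infty$. It is \emph{infinitely strong} if $E=1$.
\end{definition}

Every Borel function of polynomial growth may be used as a test function. An integrating factor gives Duhamel's formula
\begin{equation}\label{eq:duh}
f(x)=e^{-\int_a^x\nu/\xi}f(a)+\int_a^x\xi^{-1}e^{-\int_s^x\nu/\xi}\,Q^+(s)\,ds .
\end{equation}
It is used on $\{\xi>0\}$ with $a<x$ and on $\{\xi<0\}$ with $a>x$, so that both terms are nonnegative.

The next lemma collects elementary properties of the collisions. Part (iii) is a Povzner inequality in the averaged form of \cite{Bob}. Part (iv) concerns the wedge
\[
\cW_\epsilon=\{v:\ |\xi|\le\epsilon|v|\},\qquad0<\epsilon\le\tfrac12 .
\]

\begin{lemma}\label{lem:elem}
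Let $f\ge0$ be axisymmetric, have finite moments, and satisfy \eqref{eq:flux} with $E\ge1$. Let $z\in\R^3$.

{\rm(i)} For every unit vector $n$, Borel set $T\subset\R$ and convex function $h$,
\begin{align}
|v-v_*|\,\sigma\{v'\cdot n\in T\}&\le|T|,\label{eq:arch}\\
\int h(|v'-z|^2)\,d\sigma&\le\frac1s\int_0^sh(t)\,dt,\qquad s=|v-z|^2+|v_*-z|^2.\label{eq:conv}
\end{align}

{\rm(ii)} One has $\rho\ge1$, $m_4\ge1$, $\int|\xi|\,df\le\sqrt\rho$, $\nu(v)\ge|\rho v-v_0|$, and
\begin{equation}\label{eq:id}
\int\xi\,|v-z|^2df=E-1+|z-v_0|^2 .
\end{equation}

{\rm(iii)} If $n_k=\int|v-z|^kdf$, then for every integer $k\ge3$
\begin{equation}\label{eq:pov}
\int|v-z|^kdQ(f)\le-\frac{k-2}{k+2}\,\rho\,n_{k+1}+C_kn_1n_k .
\end{equation}

{\rm(iv)} Let $\omega=\omega(|v|)\ge0$ be nondecreasing with $\omega(2r)\le2^k\omega(r)$, and let $W=\int|v|\omega\,df$. Then
\begin{equation}\label{eq:wedge}
\frac1\rho\int\omega\,d(Q^++\nu f)\le C_kW,\qquad
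\frac1\rho\int_{\cW_\epsilon}\omega\,dQ(f)\le C_k\epsilon W-\frac12\int_{\cW_\epsilon}|v|\omega\,df .
\end{equation}
\end{lemma}

\section{Estimates uniform in the Mach number}
\label{sec:est}

This section bounds an arbitrary $f\in\cS$. No constant in it depends on $f$ or on $E\in[1,2]$. The proofs are in Appendix \ref{app:est}.

\subsection{Moments in the mass variable}

Introduce the mass variable $y$ by $dy=\rho\,dx$. Since $\rho\ge1$, it ranges over all of $\R$. In this subsection and the next, lengths are measured in $y$.

\begin{lemma}\label{lem:mom}
For $k=1$ and for every integer $k\ge3$,
\[
\int_y^{y+1}m_{k+1}\,dy\le C_k,\qquad G_k:=\int|\xi||v|^kdf\le C_k .
\]
There are constants $\Lambda_0\ge1$ and $L_0$ such that every component of the open set $\{\rho>\Lambda_0\}$ has length at most $L_0$.
\end{lemma}

\begin{corollary}\label{cor:freq}
There are $a_0,c>0$ such that $\int_{|v|\ge a_0}|v|\,df\ge c$. For every $d>0$ there is $c_d>0$ such that
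\[
\nu(x,v)\ge c_d(1+|v|)\qquad\text{whenever}\quad E-1+|v-v_0|^2\ge d .
\]
In particular, $\nu\ge\nu_0(1+|v|)$ on $\{\xi\le\frac12\}$, with a constant $\nu_0\in(0,1]$.
\end{corollary}

\subsection{Cold dense layers}

Let $I$ be a component of $\{\rho>\Lambda_0\}$. The first lemma shows that collisions cannot concentrate on a small part of $I$. The second one takes the place of the entropy estimate.

\begin{lemma}\label{lem:equi}
Let $\omega$ and $W$ be as in Lemma \ref{lem:elem}{\rm(iv)}, with $k=4$ and $\omega\le1$. Then for every measurable $T\subset I$
\[
\int_TW\,dy\le C|T|^{1/3}\Big(1+\int_IW\,dy\Big).
\]
\end{lemma}

\begin{lemma}\label{lem:thin}
For every $\ell>0$ there is $\Lambda(\ell)\ge\Lambda_0$ such that $|I\cap\{\rho>\Lambda(\ell)\}|\le\ell$.
\end{lemma}

\begin{corollary}\label{cor:slow}
The flux $j_\eta=\int_{|\xi|\le\eta}|\xi|\,df$ tends to zero as $\eta\to0$, uniformly in $x$ and in $f\in\cS$.
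\end{corollary}

\subsection{Pointwise bounds}

\begin{thm}[Uniform bounds]\label{thm:unif}
For all $f\in\cS$, $k\ge0$, $\tau>0$ and $x,x'\in\R$,
\[
\int(1+|v|)^kdf(x)\le C_k,\qquad f(x,\{|\xi|<\tau\})\le C\tau,\qquad\|f(x)-f(x')\|\le C|x-x'|^{1/2}.
\]
Every sequence in $\cS$ has a subsequence that converges to an element of $\cS$, weakly and with all moments, locally uniformly in $x$.
\end{thm}

\section{Properties of the steady solutions}
\label{sec:prop}

This section determines the regularity and the end states of the elements of $\cS$. The proofs are in Appendix \ref{app:prop}.

\subsection{Behaviour near the Dirac mass}

For $f\in\cS_1$ set
\[
\alpha(x)=f(x,\{v_0\}),\qquad g=f-\alpha\delta_{v_0},\qquad\gamma(x)=\nu(x,v_0)=\int|v-v_0|\,dg(x),
\]
and let $B_r=\{|v-v_0|<r\}$. By \eqref{eq:arch} the measure $Q^+$ has no atoms. Hence \eqref{eq:B} splits into
\begin{equation}\label{eq:split}
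\alpha'=-\gamma\alpha,\qquad\xi\,\partial_xg+\nu g=Q^+(g,g)+2\alpha\,Q^+(\delta_{v_0},g).
\end{equation}
In particular, $\alpha$ is either identically zero or everywhere positive.

\begin{lemma}\label{lem:near}
There is $\gamma_0\in(0,1)$ with the following property. If $f\in\cS_1$ and $\gamma\le\gamma_0$ on a half-line with endpoint $x_0$, then $\gamma$ is integrable on that half-line, and on it
\[
\|f(x)-\delta_{v_0}\|\le Ce^{-|x-x_0|/200}.
\]
\end{lemma}

The next lemma shows that a solution which has left the Dirac mass cannot return to it.

\begin{lemma}\label{lem:return}
There is $\gamma_1\in(0,\gamma_0)$ such that every $f\in\cS_1$ with $f\not\equiv\delta_{v_0}$ has these properties.

{\rm(i)} $\gamma(x)>0$ for all $x$.

{\rm(ii)} If $\alpha\not\equiv0$, then $\liminf_{r\to0}r^{-2}g(x,B_r)>0$ for all $x$.

{\rm(iii)} There is no half-line $[x_0,\infty)$ on which $\gamma\le\gamma_0$.

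{\rm(iv)} If $\gamma(x_0)\ge\gamma_0$, then $\gamma\ge\gamma_1$ on $[x_0,\infty)$.
\end{lemma}

\subsection{Regularity}

Call $f\in\cS$ \emph{nondegenerate} on an interval if $\nu(x,v)\ge c(1+|v|)$ for some $c>0$, all $v$, and all $x$ in that interval. By Corollary \ref{cor:freq}, this holds on $\R$ when $E>1$. When $E=1$, it holds on any interval where $\gamma$ has a positive lower bound, by the same corollary and the inequality $\nu\ge\gamma-\rho|v-v_0|$.

\begin{lemma}\label{lem:reg}
{\rm(a)} If $f\in\cS$ is nondegenerate on $\R$, then $f(x)$ has a density, and $f(x,v)\le C_k(1+|v|)^{-k}$ for all $k$.

{\rm(b)} If $f\in\cS_1$ is nondegenerate on $[0,\infty)$ and $\gamma\le\gamma_0$ on $(-\infty,0]$, then $g(x)$ has a density, and there is $\kappa>0$ such that for all $k$
\begin{equation}\label{eq:gbound}
g(x,v)\le C_k\min\{1,e^{\kappa x}\}\,|v-v_0|^{-1}(1+|v|)^{-k}.
\end{equation}
These bounds hold for every $x$ and almost every $v$.
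\end{lemma}

\subsection{End states}

\begin{lemma}\label{lem:H}
If $f\in\cS_E$ is nondegenerate on $\R$, then either $f$ is a constant Maxwellian, or $1<E<25/16$ and $f$ is a shock profile.
\end{lemma}

\begin{thm}[Classification]\label{thm:class}
Every $f\in\cS_1$ is the constant $\delta_{v_0}$, the constant $M_+$, or an infinitely strong shock profile.
\end{thm}

\section{Moment method by operator projection}
\label{sec:mom}

This section produces nonconstant elements of $\cS$. Fix $E_0\in(1,25/16)$, a number $R\ge2$ and an order $N\ge1$. The proofs are in Appendix \ref{app:mom}.

\subsection{Weighted polynomial space}

Let $\Omega_\pm=\{\pm\xi\ge1/R,\ |v|\le R\}$ and $\Omega=\Omega_+\cup\Omega_-$. Let $V_N$ be the space of functions on $\Omega$ whose restrictions to $\Omega_+$ and to $\Omega_-$ are polynomials in $(\xi,|v|^2)$ of degree at most $N$. It contains the space $\cI=\mathrm{span}\{1,\xi,|v|^2\}$ of axisymmetric collision invariants.

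For $\lambda\in V_N$ take the weight $f=e^\lambda$ on $\Omega$. The Gram--Schmidt process in $L^2(\Omega_\pm,f\,dv)$ gives two families of orthonormal polynomials $\{P_i^\pm\}$, which depend on $\lambda$ and together span $V_N$. The orthogonal projection of $L^2(\Omega,f^{-1}dv)$ onto the weighted space $fV_N$ is
\[
\Pi[\lambda]h=\sum_{\pm}\sum_i\Big(\int_{\Omega_\pm}hP_i^\pm\,dv\Big)fP_i^\pm .
\]

\subsection{Derivation of the moment model}

Let $Q_R(f)=Q_R^+-\nu_Rf$ be the collision operator in which the rate $|v-v_*|$ is multiplied by
\[
\chi=\min\Big\{1,\ 4-\frac{2(|v|^2+|v_*|^2)}{R^2}\Big\}\,1_\Omega(v)1_\Omega(v_*)1_\Omega(v')1_\Omega(v'_*).
\]
Let $\cM[f]=e^\ell$, with $\ell\in\cI$, be determined by $\int_\Omega\psi\,\cM[f]\,dv=\int\psi\,df$ for all $\psi\in\cI$. Projecting the derivatives, their product with $\xi$, and the collision term gives
\begin{equation}\label{eq:model}
\Pi[\lambda]\partial_tf+\Pi[\lambda]\big(\xi\,\Pi[\lambda]\partial_xf\big)
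=\Pi[\lambda]\Big(Q_R(f)+\frac1N(\cM[f]-f)\Big).
\end{equation}
In a fixed basis $\{\psi_i\}$ of $V_N$ this reads
\[
B^0\partial_t\lambda+B^1\partial_x\lambda=q(\lambda),\qquad
B^0_{ij}=\int_\Omega\psi_i\psi_jf\,dv,\quad B^1_{ij}=\int_\Omega\xi\psi_i\psi_jf\,dv .
\]

\begin{thm}[Hyperbolicity]\label{thm:hyp}
The system \eqref{eq:model} is well defined and symmetric hyperbolic at every $\lambda\in V_N$, and the moduli of its characteristic speeds lie in $[1/R,R]$. Its steady form is the smooth differential equation
\begin{equation}\label{eq:ode}
\lambda'=B^1(\lambda)^{-1}q(\lambda).
\end{equation}
This equation conserves the three fluxes in \eqref{eq:flux}, and its set of equilibria is $\cI$. The function $\int_\Omega\xi(f\log f-f)\,dv$ decreases strictly along every nonconstant orbit.
\end{thm}

\subsection{Connecting orbits}

By Theorem \ref{thm:unif} we may fix $K$ such that $\rho+m_2<K$ for all elements of $\cS$. A solution of \eqref{eq:ode}, or an axisymmetric measure solution of
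\begin{equation}\label{eq:BR}
\xi\,\partial_xf=Q_R(f)\quad\text{on }\Omega,
\end{equation}
is called \emph{admissible} if it is defined on $\R$, satisfies \eqref{eq:flux} with $E\in[E_0,2]$, and has $\rho+m_2\le K$ everywhere.

\begin{lemma}\label{lem:lambda}
The admissible solutions of \eqref{eq:ode} satisfy $|\lambda(x)|\le C_{R,N}$ for all $x$.
\end{lemma}

\begin{lemma}\label{lem:limit}
{\rm(i)} For fixed $R$ and $N\to\infty$, any sequence of admissible solutions of \eqref{eq:ode} has a subsequence converging to an admissible solution of \eqref{eq:BR}.

{\rm(ii)} For $R\to\infty$, any sequence of admissible solutions of \eqref{eq:BR} has a subsequence converging to an element of $\cS$.

In both cases the measures $f(x)$ converge weakly and with all moments, for every $x$.
\end{lemma}

\begin{thm}[Connecting orbits]\label{thm:orbit}
If $R$ is sufficiently large and $N\ge N(R)$, then \eqref{eq:ode} has an admissible heteroclinic solution with $E=E_0$ and $\rho(0)=8/5$. Every limit of these solutions, first as $N\to\infty$ and then as $R\to\infty$, is a shock profile in $\cS_{E_0}$.
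\end{thm}

\section{The infinitely strong shock wave}
\label{sec:main}

This section lets $E$ tend to one and gives the main result, which is proved in Appendix \ref{app:main}.

\begin{thm}[Grad's limit]\label{thm:main}
For the hard-sphere equation \eqref{eq:B} the following statements hold.

{\rm(i) Existence.} There is an infinitely strong shock profile.

{\rm(ii) Convergence.} Let $f_i$ be any shock profiles with Mach numbers tending to infinity. After translations in $x$ and passage to a subsequence, there is an infinitely strong shock profile $f$ such that
\[
\sup_{x\in\R}\Big|\int\phi\,df_i(x)-\int\phi\,df(x)\Big|\to0
\]
for every continuous function $\phi$ of polynomial growth.

{\rm(iii) Structure.} Every infinitely strong shock profile has the form \eqref{eq:grad}, where
\[
\alpha(x)=\exp\Big(-\int_{-\infty}^x\!\int|v-v_0|\,g(s,v)\,dv\,ds\Big)
\]
decreases strictly from $1$ to $0$, and $g\ge0$ satisfies \eqref{eq:split} and \eqref{eq:gbound}. Both end states are attained in total variation, the upstream one at an exponential rate.

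{\rm(iv) Singularity.} For every such profile and every $x$,
\[
\liminf_{r\to0}\ r^{-2}\int_{|v-v_0|<r}g(x,v)\,dv>0 .
\]
Consequently, for $p\ge1$, one has $g(x,\cdot)\in L^p(\R^3)$ if and only if $p<3$.
\end{thm}

\begin{remark}
Uniqueness of the profiles up to translation is not proved here, and this is why (ii) involves a subsequence. Axial symmetry and boundedness of the moments in $x$ are part of Definition \ref{def:S}, but no uniformity in $i$ is assumed in (ii).
\end{remark}

\section{Conclusions}
\label{sec:con}

The paper constructed the infinitely strong shock wave of a hard-sphere gas and showed that such waves are the limits of strong shock profiles. The limit has the form predicted by Grad, and its regular part is singular at the upstream velocity, as the simulations had indicated. The solutions came from moment systems obtained by operator projection, whose characteristic speeds never vanish. They were controlled by a density bound that uses only the conserved fluxes and the geometry of the collisions. The uniqueness and stability of the profile, and the extension to other collision kernels, remain open.

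\begin{appendices}

\section{Proofs in Section \ref{sec:pre}}
\label{app:pre}

\subsection{Proof of Lemma \ref{lem:elem}}
\begin{proof}
(i) By Archimedes' theorem, $\sigma\cdot n$ is uniformly distributed on $[-1,1]$. Thus $v'\cdot n$ is uniform on an interval of length $|v-v_*|$, which gives \eqref{eq:arch}. Similarly,
\[
|v'-z|^2=\frac s2+|v-v_*|\,\sigma\cdot\Big(\frac{v+v_*}2-z\Big)
\]
is uniform on a subinterval of $[0,s]$ centred at $s/2$. The mean of a convex function over an interval with fixed centre is nondecreasing in its length. This gives \eqref{eq:conv}.

(ii) The first three bounds follow from \eqref{eq:flux} and the Cauchy--Schwarz inequality. By symmetry, $\int v\,df=\int\xi v\,df=v_0$. The bound on $\nu$ is then the triangle inequality, and \eqref{eq:id} follows by expanding the square.

(iii) Use \eqref{eq:conv} with $h(t)=t^{k/2}$. Since $|v-v_*|$ and $\sqrt s$ are at most $|v-z|+|v_*-z|$,
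\begin{equation}\label{eq:gain}
\int|v-z|^kdQ^+\le\frac2{k+2}\iint(|v-z|+|v_*-z|)^{k+1}df\,df_*\le\frac4{k+2}\rho\,n_{k+1}+C_kn_1n_k .
\end{equation}
For the loss term use $\nu(v)\ge\rho|v-z|-n_1$.

(iv) The number $V=|v|+|v_*|$ bounds $|v|$, $|v'|$ and $|v-v_*|$, and
\[
V\omega(V)\le2^{k+1}\big(|v|\omega(|v|)+|v_*|\omega(|v_*|)\big).
\]
This proves the first inequality. If $v'\in\cW_\epsilon$, then $|\xi'|\le\epsilon V$. By \eqref{eq:arch}, it follows that $\int_{\cW_\epsilon}\omega\,dQ^+\le2\epsilon\iint V\omega(V)\,df\,df_*$. Finally, $\nu\ge\rho|w|\ge\rho|v|/2$ on $\cW_\epsilon$.
\end{proof}

\section{Proofs in Section \ref{sec:est}}
\label{app:est}

A dot denotes $d/dy$. For every test function $\phi$, the flux $\int\xi\phi\,df$ is Lipschitz in $y$, with derivative $\rho^{-1}\int\phi\,dQ(f)$ almost everywhere.

\subsection{Proof of Lemma \ref{lem:mom}}
\begin{proof}
Let $k\ge3$. Use \eqref{eq:pov} with $z=0$, the bound $m_k\le\rho^{1/(k+1)}m_{k+1}^{k/(k+1)}$ and Young's inequality. They give
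\[
\frac1\rho\int|v|^kdQ(f)\le-\frac1{10}m_{k+1}+C\rho^{-k}m_1^{k+1}.
\]
Moreover $m_1\le\int_{\cW_\epsilon}|v|\,df+\sqrt\rho/\epsilon$. By H\"older's inequality and $\rho^{-(k-1)/2}\le\rho^{-1}$, the last term is therefore at most
\[
A\int_{\cW_\epsilon}|v|^{k+1}df+A\epsilon^{-k-1}\rho^{-1},
\]
where $A$ depends only on $k$. Add $2A$ times the second inequality in \eqref{eq:wedge} with $\omega=|v|^k$, and fix $\epsilon$ small. The function $\Phi=\int\xi|v|^k(1+2A1_{\cW_\epsilon})\,df$ then satisfies
\begin{equation}\label{eq:Phi}
\dot\Phi\le-\frac1{20}m_{k+1}+\frac C\rho,\qquad|\Phi|\le(1+2A)m_{k+1}.
\end{equation}
Hence $\dot\Phi\le-c|\Phi|+C$. If $\Phi>C/c$ at some point, then $\Phi$ is unbounded as $y\to-\infty$. If $\Phi<-C/c$ at some point, then it is unbounded as $y\to+\infty$. Since $\Phi$ is bounded, $|\Phi|\le C/c$. Integration of \eqref{eq:Phi} now bounds $\int_y^{y+1}m_{k+1}$.

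Take $k=3$ and recall that $m_4\ge1$. For $\Lambda_0$ large, \eqref{eq:Phi} gives $\dot\Phi\le-1/40$ on $\{\rho>\Lambda_0\}$. Together with $|\Phi|\le C/c$, this bounds the length of each component.

For $k=1$ use the test function $|\xi|$. As $\xi'$ is uniform on an interval of length $|v-v_*|$, one has $\int|\xi'|\,d\sigma\ge|v-v_*|/4$. Also
\[
\iint|v-v_*|^2df\,df_*\ge2\rho\int|w|^2df=2\rho(m_2-1),\qquad\int|\xi|\nu\,df\le2\rho\sqrt{m_2}.
\]
Therefore
\[
\frac d{dy}\int\xi|\xi|\,df\ge\frac12(m_2-1)-2\sqrt{m_2}\ge\frac14m_2-5 .
\]
Since $|\int\xi|\xi|\,df|\le1$, this bounds $\int_y^{y+1}m_2$.

Finally $G_k\le m_{k+1}$, and $|\dot G_k|\le Cm_{k+1}$ by \eqref{eq:wedge}. So $G_k(y)\le C\int_y^{y+1}m_{k+1}\le C_k$.
\end{proof}

\subsection{Proof of Corollary \ref{cor:freq}}
\begin{proof}
For $0<a_0<1<L$, splitting the energy flux gives
\[
1\le E\le a_0G_1+L^2\int_{|v|\ge a_0}|v|\,df+G_3/L .
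\]
Choose $a_0$ small and $L$ large. In the same way, \eqref{eq:id} gives
\[
E-1+|z-v_0|^2\le L^2(1+|z|)\,\nu(z)+(1+|z|)^2G_3/L .
\]
If the left side is at least $d$, then it is at least $c(d)(1+|z|)^2$ with $c(d)>0$. For $L$ large the last term is absorbed.
\end{proof}

\subsection{Proof of Lemma \ref{lem:equi}}
\begin{proof}
Put $X=1+\int_IW\,dy$ and $J=\int|\xi|\omega\,df$. At the endpoints of $I$ one has $\rho=\Lambda_0$, and hence
\[
J\le\sqrt{\Lambda_0},\qquad
\int_{\cW_\epsilon}|\xi|\,df\le\Big(\rho\int_{\cW_\epsilon}\xi^2df\Big)^{1/2}\le(\Lambda_0\epsilon G_1)^{1/2}.
\]
The first inequality in \eqref{eq:wedge} gives $|\dot J|\le CW$, so $J\le CX$ on $I$. Integration of the second one over $I$ gives
\[
\int_I\int_{\cW_\epsilon}|v|\omega\,df\,dy\le C\sqrt\epsilon\,X .
\]
Since $W\le\int_{\cW_\epsilon}|v|\omega\,df+J/\epsilon$, we obtain $\int_TW\,dy\le C(\sqrt\epsilon+|T|/\epsilon)X$. Take $\epsilon=|T|^{2/3}$ if this lies in $(0,\frac12]$. Otherwise the claim is trivial.
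\end{proof}

\subsection{Proof of Lemma \ref{lem:thin}}
\begin{proof}
For $0<\eta<1$ let
\[
\psi(v)=\log(\eta^2+|v|^2),\qquad\omega(r)=\min\{1,r/\eta\}^4,\qquad\Psi=\int\xi\psi\,df,\qquad W=\int|v|\omega\,df .
\]
Then
\begin{equation}\label{eq:Psi}
\dot\Psi=\frac1{2\rho}\iint|v-v_*|\,\Delta\,df\,df_*,\qquad\Delta=2\int\psi(v')\,d\sigma-\psi(v)-\psi(v_*).
\end{equation}

\emph{Step 1: one collision.} Let $|v_*|\le|v|$, $p=|v|^2/\eta^2$, $q=|v_*|^2/\eta^2$ and $s=p+q$. Applying \eqref{eq:conv} to $h(t)=-\log(\eta^2+t)$ gives
\[
\Delta\ge b(s)-\log\Big(1+\frac{pq}{1+s}\Big),\qquad b(s)=\Big(1+\frac2s\Big)\log(1+s)-2 .
\]
The function $b(s)$ is twice the mean of $\log(1+t)$ over $[0,s]$ minus its value at $s$, so it is positive by strict concavity. It behaves like $s^2/6$ at zero and like $\log s$ at infinity. Hence $b(s)\ge c(\min\{1,p\}^2+\log^+p)$.

Note that $pq/(1+s)\le q\min\{1,p\}$. If $p\le1$, then $\Delta\ge-p^2$. If $p\ge1$, then $\Delta\ge\log(1+s)-2-\log(1+q)\ge-2$. Thus, for a small absolute constant $\beta\le\frac12$,
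\begin{align}
\Delta&\ge-2\omega(|v|)&&\text{if }|v_*|\le|v|,\label{eq:D1}\\
\Delta&\ge c\big(\omega(|v|)+\log^+(|v|/\eta)\big)&&\text{if }|v_*|\le\beta\min\{|v|,\eta\}.\label{eq:D2}
\end{align}

\emph{Step 2: the balance of $\Psi$.} By \eqref{eq:Psi} and \eqref{eq:D1}, $\dot\Psi\ge-4W$ almost everywhere. Let
\[
Z=\{y\in I:\ \rho>\eta^{-6},\ m_2\le\eta^{-1}\}.
\]
On $Z$ one has
\[
\int_{|v|<\eta^2}|v|\omega\,df\le\eta^2m_2\le\eta,\qquad
\frac1\rho f(\{|v|>\beta\eta^2\})\le\frac{m_2}{\rho\beta^2\eta^4}\le\frac\eta{\beta^2}.
\]
Apply \eqref{eq:D2} to the pairs with $|v|\ge\eta^2$ and $|v_*|\le\beta\eta^2$, for which $|v-v_*|\ge|v|/2$. Apply \eqref{eq:D1} to the other pairs with $|v_*|\le|v|$. For $\eta$ below an absolute constant, this gives on $Z$
\begin{align*}
\dot\Psi&\ge c\int_{|v|\ge\eta^2}|v|\big(\omega+\log^+(|v|/\eta)\big)df-4\eta-4\beta^{-2}\eta W\\
&\ge c_1\big(W+\log(1/\eta)\big)-C .
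\end{align*}
The last step uses the first part of Corollary \ref{cor:freq}.

Since $|\xi\psi|\le C(1+|\xi||v|)$ uniformly in $\eta$, we have $|\Psi|\le C$ at the endpoints of $I$. Integrating over $I$, whose length is at most $L_0$, we obtain
\begin{equation}\label{eq:bal}
c_1\int_ZW\,dy+c_1|Z|\log\frac1\eta\le C+4\int_{I\setminus Z}W\,dy .
\end{equation}

\emph{Step 3: a gap in the values of the density.} Let $\Lambda$ be large and $\eta=e^{-\Lambda/6}$. Suppose that
\begin{equation}\label{eq:gap}
|I\cap\{\Lambda<\rho\le e^\Lambda\}|\le\ell_0,
\end{equation}
where $\ell_0$ is an absolute constant chosen below. By Lemma \ref{lem:mom}, $\int_Im_2\,dy\le C$, so $|I\cap\{m_2>\eta^{-1}\}|\le C\eta\le\ell_0$. Hence $I\setminus Z$ is covered by $I\cap\{\rho\le\Lambda\}$ and a set of measure at most $2\ell_0$. On the first set $W\le m_1\le\sqrt{\Lambda m_2}$. On the second we use Lemma \ref{lem:equi}. This gives
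\[
\int_{I\setminus Z}W\,dy\le C\sqrt\Lambda+C\ell_0^{1/3}\Big(1+\int_{I\setminus Z}W\,dy+\int_ZW\,dy\Big).
\]
For $\ell_0$ small, it follows that $4\int_{I\setminus Z}W\,dy\le C\sqrt\Lambda+c_1\int_ZW\,dy$. Then \eqref{eq:bal} gives $|Z|\le C\Lambda^{-1/2}$. Therefore \eqref{eq:gap} implies
\[
|I\cap\{\rho>e^\Lambda\}|\le|Z|+C\eta\le C\Lambda^{-1/2}.
\]

\emph{Step 4: such a gap exists.} Take $\Lambda_1$ large, put $\Lambda_{i+1}=e^{\Lambda_i}$, and fix an integer $i_0>L_0/\ell_0$. The sets $I\cap\{\Lambda_i<\rho\le\Lambda_{i+1}\}$ are disjoint, so \eqref{eq:gap} holds for $\Lambda=\Lambda_i$ with some $1\le i\le i_0$. Hence $|I\cap\{\rho>\Lambda_{i_0+1}\}|\le C\Lambda_1^{-1/2}$. Choose $\Lambda_1$ so that this is at most $\ell$, and set $\Lambda(\ell)=\Lambda_{i_0+1}$.
\end{proof}

\subsection{Proof of Corollary \ref{cor:slow}}
\begin{proof}
Apply Lemma \ref{lem:equi} with $\omega=1$, so that $W=m_1$, and with $T_\ell=I\cap\{\rho>\Lambda(\ell)\}$. It gives
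\[
\int_Im_1\,dy\le C\sqrt{\Lambda(\ell)}+C\ell^{1/3}\Big(1+\int_Im_1\,dy\Big).
\]
One fixed small value of $\ell$ shows that $\int_Im_1\,dy\le C$. The same lemma then gives $\int_{T_\ell}m_1\,dy\le C\ell^{1/3}$ for all $\ell$.

Where $\rho\le\Lambda(\ell)$, we have $j_\eta\le\eta\Lambda(\ell)$. Any other point is joined to such a point by an interval contained in one of the sets $T_\ell$. Since $|dj_\eta/dy|\le Cm_1$, it follows that $j_\eta\le\eta\Lambda(\ell)+C\ell^{1/3}$ everywhere. Let first $\eta\to0$ and then $\ell\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:unif}}
\begin{proof}
Let $\mu_k=\sup_x\int(1+|v|)^kdf$, which is finite by definition. By \eqref{eq:arch}, the $\xi$-marginal of $(1+|v|)^kQ^+$ has a density bounded by $2^{k+1}\mu_0\mu_k$. Let $\tau\le\frac12$. Use \eqref{eq:duh} on $\{0<|\xi|<\tau\}$, where $\nu\ge\nu_0$, and let $|a|\to\infty$. Since $\int_0^\infty|\xi|^{-1}e^{-\nu_0s/|\xi|}ds=1/\nu_0$, we obtain
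\begin{equation}\label{eq:slab}
\int_{|\xi|<\tau}(1+|v|)^kdf(x)\le2^{k+2}\nu_0^{-1}\tau\mu_0\mu_k ,
\end{equation}
at first with the plane $\{\xi=0\}$ omitted. Testing the equation with the indicator of this plane shows that it carries no mass for almost every $x$. The left side of \eqref{eq:slab} is lower semicontinuous in $x$, so the inequality holds as written for every $x$.

Take $k=0$ and $\tau=\nu_0/(16\mu_0)$. By Corollary \ref{cor:slow} there is an absolute $\eta>0$ with $j_\eta\le\nu_0/64$. Then
\[
\rho\le f(\{|\xi|<\tau\})+\frac{j_\eta}\tau+\frac1{\eta^2}\int\xi^2df\le\frac{\mu_0}4+\frac{\mu_0}4+\frac1{\eta^2}.
\]
Hence $\mu_0\le2\eta^{-2}$.

For integers $k\ge3$, \eqref{eq:slab} and the bound on $G_k$ now give $\mu_k\le C_k\tau\mu_k+C_k/\tau$. A small $\tau$ yields $\mu_k\le C_k$. Next, $\|Q(f)\|\le C$, so
\[
\|f(x)-f(x')\|\le C\tau+C|x-x'|/\tau .
\]
The choice $\tau=|x-x'|^{1/2}$ gives the H\"older bound.

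Compactness follows from the theorems of Prokhorov and Arzel\`a--Ascoli. The equation passes to the limit because $|v-v_*|\int\phi(v')\,d\sigma$ is continuous in $(v,v_*)$ for continuous $\phi$, and all moments are bounded.
\end{proof}

\section{Proofs in Section \ref{sec:prop}}
\label{app:prop}

\subsection{Proof of Lemma \ref{lem:near}}
\begin{proof}
Put $\hat v=v-v_0$ and $n_k=\int|\hat v|^kdf$, so that $n_1=\gamma$. By \eqref{eq:id}, $\int\xi|\hat v|^2df=0$. On $\{\xi<0\}$ one has $|\hat v|\ge\max\{1,|\xi|\}$, and on $\{\xi\le\frac12\}$ one has $|\hat v|\ge\frac12$. Hence
\[
\int_{\xi>1/2}|\hat v|^2df\le2\int_{\xi<0}|\xi||\hat v|^2df\le2n_5,\qquad\int_{\xi\le1/2}|\hat v|^2df\le8n_5 .
\]
Thus $n_2\le10n_5$ and $n_4\le11n_5$, and $\Phi=\int\xi|\hat v|^4df$ satisfies $|\Phi|\le12n_5$. Apply \eqref{eq:pov} with $z=v_0$ and $k=4$. If $\gamma_0$ is small and $\gamma\le\gamma_0$, then
\[
\Phi'\le-\tfrac13n_5+C\gamma n_5\le-\tfrac14n_5\le-\tfrac1{48}|\Phi| .
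\]
Since $\Phi$ is bounded, it is nonpositive if the half-line is $(-\infty,x_0]$, and nonnegative if it is $[x_0,\infty)$. In both cases $|\Phi(x)|\le Ce^{-|x-x_0|/48}$. The integral of $n_5$ over the part of the half-line beyond $x$ is at most $4|\Phi(x)|$. As $\gamma\le\sqrt{\rho n_2}\le C\sqrt{n_5}$, summation over unit intervals bounds the corresponding integral of $\gamma$ by $Ce^{-|x-x_0|/96}$.

Now $\|Q(f)\|\le4\rho\gamma$. Therefore $\xi f(x)$ converges in total variation, at this rate, at the infinite end of the half-line. The limit has total mass one. It is concentrated at $v_0$, because $\int\min\{1,|\hat v|\}|\xi|\,df\le2\gamma$. So it equals $\delta_{v_0}$. Finally, Theorem \ref{thm:unif} gives $\|f-\delta_{v_0}\|\le C\tau+\tau^{-1}\|\xi f-\delta_{v_0}\|$ for $\tau\le1$. Take $\tau=e^{-|x-x_0|/192}$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:return}}
\begin{proof}
We first prove the conclusion of (ii) at any point $x$ with $\alpha(x)>0$ and $\gamma(x)>0$. By continuity in total variation there is $d\in(0,\frac12)$ such that
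\[
\alpha(s)\ge d,\qquad f(s,\{d\le|\hat v|\le1/d\})\ge d\qquad\text{for }s\in[x-d,x].
\]
The sphere with diameter $[v_0,v_*]$ has the fraction $r^2/|\hat v_*|^2$ of its area in $B_r$, provided that $r\le|\hat v_*|$. So $Q^+(s,B_r)\ge d^3r^2$ for $r\le d$. By \eqref{eq:duh}, $g(x,B_r)\ge c(x)r^2$ with $c(x)>0$.

(i) Suppose that $\gamma(x_*)=0$. Then $f(x_*)=\delta_{v_0}$, and $\alpha>0$ everywhere. If $\gamma(x)>0$ for some $x<x_*$, then $g(x,B_{1/2})>0$. Formula \eqref{eq:duh} then gives $g(x_*,B_{1/2})>0$, which is false. For $x>x_*$, the same formula shows that $f(x)$ has no mass on $\{\xi<0\}$, since $f(x_*)$ has none. It has none on $\{\xi=0\}$ either, so $\int\xi|\hat v|^2df=0$ forces $f(x)=\delta_{v_0}$. Hence $f\equiv\delta_{v_0}$. This proves (i), and with it (ii).

(iii) Suppose that $\gamma\le\gamma_0$ on $[x_0,\infty)$. By Lemma \ref{lem:near}, $\alpha(x)\to1$. So (ii) gives $g(x_0,B_r)>0$ for all $r>0$. For $r\le\frac12$ one has $\nu/\xi\le2(\rho r+\gamma)$ on $B_r$, and $\gamma$ is integrable. By \eqref{eq:duh},
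\[
g(x,B_r)\ge c_re^{-Cr(x-x_0)},\qquad x\ge x_0,
\]
with $c_r>0$ and $C$ independent of $r$. For small $r$ this contradicts the decay in Lemma \ref{lem:near}.

(iv) If there is no such $\gamma_1$, then after translations there are $f_i\in\cS_1$ and $b_i>0$ for which $\gamma(0)=\gamma_0$, $\gamma\le\gamma_0$ on $[0,b_i]$, and $\gamma(b_i)\to0$. By Theorem \ref{thm:unif}, a subsequence converges to some $f\in\cS_1$ with $\gamma(0)=\gamma_0$. If $b_i\to\infty$, this contradicts (iii). If a subsequence of $b_i$ is bounded, it contradicts (i).
\end{proof}

\subsection{Proof of Lemma \ref{lem:reg}}
\begin{proof}
The use of integrals over planes goes back to Carleman \cite{Car}. We treat both cases together. Let $c\le\nu_0$ be a constant of nondegeneracy. In case (a) put $g=f$ and $\vartheta=1$. In case (b) put $\vartheta(x)=\min\{1,e^{\kappa x}\}$, with $\kappa=\min\{c/2,1/400\}$. Fix $k$ and set
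\[
F=(1+|v|)^kf,\qquad G=\vartheta^{-1}(1+|v|)^kg,\qquad P=Q^+(F,G).
\]
All moments of $F$ and $G$ are bounded in $x$. For $G$ in case (b), this follows from Lemma \ref{lem:near} and the Cauchy--Schwarz inequality. Since $Q^+\le2Q^+(f,g)$ and $1+|v'|\le(1+|v|)(1+|v_*|)$, we have $(1+|v|)^kQ^+\le2\vartheta P$.

\emph{Step 1: the transport estimate.} Apply \eqref{eq:duh} to $g$ and let $|a|\to\infty$. The first term disappears, by the lower bound on $\nu$ or by the upstream decay of $g$. On $\{\pm\xi>0\}$ we obtain
\begin{equation}\label{eq:trans}
G(x)\le2\int_0^\infty\mathcal K(s,\xi)\,P(x\mp s)\,ds,\qquad
\mathcal K=\begin{cases}|\xi|^{-1}e^{-cs/|\xi|},&0<|\xi|\le\frac12,\\ 2e^{-\kappa s},&|\xi|>\frac12,\end{cases}
\end{equation}
where $\kappa=c/2$ in case (a). To see this, note that $\nu/|\xi|\ge c+c/|\xi|$ and $\vartheta(x\mp s)\le e^{\kappa s}\vartheta(x)$. The first of these bounds can fail only in case (b), for $\xi>\frac12$, on the part of $[x-s,x]$ in the negative half-line. On that part the ratio $\vartheta(x-s)/\vartheta(x)$ supplies the decay rate $\kappa$.

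Let $S_0=\{|\xi|>\frac12\}$ and $S_i=\{2^{-i-1}<|\xi|\le2^{-i}\}$ for $i\ge1$. Then $\int_0^\infty\sup_{S_i}\mathcal K\,ds\le C$. So for every Borel set $A$
\begin{equation}\label{eq:dyad}
\sup_xG(x,A)\le C\sum_{i\ge0}\sup_xP(x,A\cap S_i).
\end{equation}
By \eqref{eq:arch}, $P(x,S_i)\le C2^{-i}$. Hence for every $\beta\in(0,1)$
\begin{equation}\label{eq:beta}
\sup_xG(x,A)\le C_\beta\big(\sup_xP(x,A)\big)^\beta .
\end{equation}

\emph{Step 2: $G$ is bounded in $L^2$.} Let $A=\{v\cdot n\in T\}$, with $n$ a unit vector. By \eqref{eq:arch} and \eqref{eq:beta}, $G(x,A)\le C_\beta|T|^\beta$ for all $\beta<1$. Thus the marginal of $G(x)$ in the direction $n$ has a density $G_n$, which is bounded in every $L^p(\R)$, $1\le p<\infty$, uniformly in $x$ and $n$.

Parametrize the sphere with diameter $[z,v_*]$ by $v'=z+tn$, where $t=(v_*-z)\cdot n>0$. Then $|v_*-z|\,d\sigma=\pi^{-1}t\,dn$, with $dn$ the surface measure. So $Q^+(\delta_z,G)$ has the density
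\begin{equation}\label{eq:carl}
Q^+(\delta_z,G)(z+tn)=\frac{G_n(z\cdot n+t)}{\pi t}.
\end{equation}
The integral of its power $5/2$ equals $C\iint t^{-1/2}G_n(z\cdot n+t)^{5/2}dt\,dn$, which is bounded by H\"older's inequality. Integration against $dF(z)$ shows that $P$ is bounded in $L^{5/2}$. Thus $P(x,A)\le C|A|^{3/5}$ for every Borel set $A$. Now \eqref{eq:beta} with $\beta>5/6$ shows that $G$ is bounded in $L^2(\R^3)$.

\emph{Step 3: the marginals are bounded.} Again let $A=\{v\cdot n\in T\}$. By \eqref{eq:arch} and the moment bounds,
\begin{equation}\label{eq:tail}
P(A)\le C|T|,\qquad P(A\cap\{|v|\ge L\})\le C|T|/L .
\end{equation}
For $i\ge1$ put $d_i=2^{-i}(1-n_1^2)^{-1/2}\in(0,\infty]$.

Suppose that $d_i\le1$, and let $L=d_i^{-1/9}$. Split $G=G'+G''$, where $G'=G1_{\{G\le L,\,|v|\le L\}}$. By Step 2, $\|G''\|\le C/L$, so $Q^+(F,G'')(A)\le C|T|/L$. The marginals of $G'$ are at most $\pi L^3$, so \eqref{eq:carl} gives $Q^+(F,G')(v)\le L^3\int|v-z|^{-1}dF(z)$. Each plane $\{v\cdot n=t\}$ meets $S_i\cap\{|v|\le L\}$ in a set of area at most $4Ld_i$. The integral of $|v-z|^{-1}$ over that set is at most $C(Ld_i)^{1/2}$. Together with \eqref{eq:tail}, this yields
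\[
P(A\cap S_i)\le C|T|\big(L^{-1}+L^{7/2}d_i^{1/2}\big)\le C|T|\,d_i^{1/9}.
\]

Suppose that $d_i>1$, and let $T_i=\{t\in T:\ 2^{-i-2}\le|tn_1|\le2^{-i+1}\}$. Then $\sum_i|T_i|\le4|T|$. If $v\in S_i$ and $t=v\cdot n\in T\setminus T_i$, then $2^{-i-2}\le|\xi-tn_1|\le|v|(1-n_1^2)^{1/2}$, that is, $|v|\ge d_i/4$. By \eqref{eq:tail},
\[
P(A\cap S_i)\le C|T_i|+C|T|/d_i .
\]
Since the $d_i$ form a geometric sequence, \eqref{eq:dyad} gives $G(x,A)\le C|T|$. Hence $G_n\le C$.

\emph{Step 4: conclusion.} By \eqref{eq:carl}, $P(x,v)\le C\int|v-z|^{-1}dF(x,z)$. The part $\vartheta G$ of $F$ is bounded in $L^1\cap L^2$. So $P\le C$ in case (a), and $P\le C(1+|v-v_0|^{-1})$ in case (b). By \eqref{eq:trans}, $G$ obeys the same bounds. As $k$ is arbitrary, the lemma follows.
\end{proof}

\subsection{Proof of Lemma \ref{lem:H}}
\begin{proof}
We use two known facts about hard spheres. The first is the smoothing estimate of Bouchut and Desvillettes \cite{BD},
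\begin{equation}\label{eq:BD}
\|\nabla_vQ^+(h,h)\|_{L^2}\le C\|(1+|v|)^2h\|_{L^2}^2 .
\end{equation}
The second is that a nonzero integrable function $h\ge0$ with finite energy is a Maxwellian if
\[
D(h):=\frac14\iiint|v-v_*|(h'h'_*-hh_*)\log\frac{h'h'_*}{hh_*}\,d\sigma\,dv\,dv_*
\]
vanishes; see \cite{CIP}.

By Lemma \ref{lem:reg}(a), $f\le C_k(1+|v|)^{-k}$. On $\{|\xi|>\tau,\ |v|<1/\tau\}$, the kernel in \eqref{eq:duh} and its gradient in $v$ are bounded by $C_\tau(1+|x-s|)e^{-c|x-s|}$, because $\nu$ is uniformly Lipschitz in $v$. By \eqref{eq:BD}, $f(x)$ is bounded in $H^1$ on this set. Hence $\{f(x):x\in\R\}$ is precompact in $L^1$. The functional $H(h)=\int\xi h\log h\,dv$ is bounded and continuous on its closure.

For almost every $v$, the version of $f(\cdot,v)$ given by \eqref{eq:duh} is absolutely continuous. Multiply the equation by $\log(f+\epsilon)$, integrate in $x$, and let $\epsilon\downarrow0$. This gives
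\[
\big[\xi(f\log f-f)\big]_a^b=\int_a^b(Q^+-\nu f)\log f\,dx .
\]
All terms other than $\int_a^bQ^+\log^-f\,dx$ are integrable in $v$, and hence so is that term. The usual symmetrization is therefore justified, and
\[
H(f(a))-H(f(b))=\int_a^bD(f(x))\,dx .
\]
In particular $\int_\R D\,dx<\infty$.

Let $x_i\to\pm\infty$ with $f(x_i)\to h$ in $L^1$. There are $x_i'$ with $x_i'-x_i\to0$ and $D(f(x_i'))\to0$. By Theorem \ref{thm:unif}, $f(x_i')\to h$, and Fatou's lemma gives $D(h)=0$. So $h$ is a Maxwellian satisfying \eqref{eq:flux}. There are at most two of these, and the limit sets are connected. Thus $f$ has a limit at each end.

If the two limits agree, then $D=0$ almost everywhere and $f$ is a constant Maxwellian. Otherwise $1<E<25/16$, and the limit at $-\infty$ has the larger value of $H$. On the Maxwellians satisfying \eqref{eq:flux}, $H=-\frac12\log(u^5(1-u)^3)+\text{const}$. With $u_\mp=\frac58\pm d$ one has $\theta_+-\theta_-=d/2$, and
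\[
\frac{\partial}{\partial d}\big(H(M_-)-H(M_+)\big)=4d\Big(\frac1{\theta_-}-\frac1{\theta_+}\Big)>0 .
\]
So $H(M_-)>H(M_+)$, and $f$ is a shock profile.
\end{proof}

\subsection{Proof of Theorem \ref{thm:class}}
\begin{proof}
By Lemma \ref{lem:H}, the only element of $\cS_1$ with $\inf\gamma>0$ is $M_+$. Let $f\in\cS_1$ be different from the two constants. By Lemma \ref{lem:return}(iii) and (iv), $\gamma\ge\gamma_1$ for all large $x$. Hence every limit of translates $f(\cdot+x_i)$ with $x_i\to+\infty$ equals $M_+$. By Theorem \ref{thm:unif}, $f(x)\to M_+$ weakly as $x\to+\infty$.

Since $\inf\gamma=0$, there is $x_1$ with $\gamma(x_1)<\gamma_1$. By Lemma \ref{lem:return}(iv), $\gamma<\gamma_0$ on $(-\infty,x_1]$. Lemma \ref{lem:near} then gives $f(x)\to\delta_{v_0}$ as $x\to-\infty$.
\end{proof}

\section{Proofs in Section \ref{sec:mom}}
\label{app:mom}

\subsection{Proof of Theorem \ref{thm:hyp}}
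\begin{proof}
Let $\mu\ge0$ be a measure on $\Omega$ such that
\begin{equation}\label{eq:real}
\int\ell\,d\mu>0\quad\text{for all }\ell\in\cI\setminus\{0\}\text{ with }\ell\ge0\text{ on }\Omega .
\end{equation}
The function $\ell\mapsto\int_\Omega e^\ell dv-\int\ell\,d\mu$ on $\cI$ has a positive definite Hessian and tends to infinity along every ray. Its unique minimizer defines $\cM[\mu]$. By the inverse function theorem, $\cM[\mu]$ depends smoothly on the three moments of $\mu$. This applies to $\mu=e^\lambda dv$, so $q$ is smooth.

The matrices $B^0$ and $B^1$ are symmetric, and $B^0$ is positive definite. Both are block diagonal with respect to the supports $\Omega_\pm$. On the block of $\Omega_\pm$ one has $R^{-1}B^0\le\pm B^1\le RB^0$. This proves the hyperbolicity, the bound on the speeds, and the invertibility of $B^1$.

Equation \eqref{eq:ode} says that
\begin{equation}\label{eq:weak}
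\frac d{dx}\int_\Omega\xi\psi f\,dv=\int_\Omega\psi\Big(Q_R(f)+\frac1N(\cM[f]-f)\Big)dv\qquad\text{for all }\psi\in V_N .
\end{equation}
The factor $\chi$ has the symmetries of a collision, so the right side vanishes for $\psi\in\cI$. Since $\lambda=\log f$ lies in $V_N$,
\[
\frac d{dx}\int_\Omega\xi(f\log f-f)\,dv=\int_\Omega Q_R(f)\log f\,dv-\frac1N\int_\Omega(f-\cM[f])\log\frac f{\cM[f]}\,dv .
\]
Both terms on the right are nonpositive, and the second vanishes only if $\lambda\in\cI$. Conversely, $q=0$ on $\cI$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:lambda}}
\begin{proof}
Constants in this proof may depend on $R$, $N$ and $E_0$. Every measure $\mu\ge0$ on $\Omega$ that satisfies \eqref{eq:flux} with $E\in[E_0,2]$ also satisfies \eqref{eq:real}. Indeed, let $\ell\ge0$ and $\int\ell\,d\mu=0$. Then $\int\xi\ell\,d\mu=0$. This means that $\ell$, as an affine function of $(\xi,|v|^2)$, vanishes at $(1,E)$. That point is interior to the image of $\Omega$, so $\ell=0$. These measures form a weakly compact set, and therefore $\cM[\mu]\ge c>0$ for all of them.

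Let $\psi\in V_N$ be nonnegative and supported in $\Omega_+$. By \eqref{eq:weak}, the nonnegative function $U=\int\xi\psi f\,dv$ satisfies $U'\ge c\int\psi\,dv-CU$. Integration over $[x-1,x]$ gives $U(x)\ge c\int\psi\,dv$. On $\Omega_-$ the same argument applies with $x$ reversed. Hence
\[
\int\psi f\,dv\ge c\int\psi\,dv\qquad\text{for all nonnegative }\psi\in V_N .
\]
Take $\psi=\bar\lambda-\lambda$, where $\bar\lambda=\max_\Omega\lambda$. Since $-f\log f\le1$, we get $c\int(\bar\lambda-\lambda)\,dv\le\rho\bar\lambda+|\Omega|$. Also $\bar\lambda\ge-C$, because $\rho\ge1$. All norms on $V_N$ are equivalent, so $|\lambda|\le C(1+\max\{\bar\lambda,0\})$.

On the convex bodies $\Omega_\pm$, the function $\lambda$ is Lipschitz with constant $C|\lambda|$. Thus $\lambda\ge\bar\lambda-1$ on a set of measure at least $c(1+|\lambda|)^{-3}$. As $\rho\le K$, this gives $e^{\bar\lambda}\le C(1+|\lambda|)^3$. The two inequalities together bound $|\lambda|$.
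\end{proof}

\subsection{Proof of Lemma \ref{lem:limit}}
\begin{proof}
(i) For fixed $\psi\in\bigcup_NV_N$, the functions $\int\xi\psi f\,dv$ are uniformly Lipschitz for large $N$, by \eqref{eq:weak}. Such $\psi$ are dense in the axisymmetric continuous functions on $\Omega$, and $|\xi|\ge1/R$. So a subsequence of $f(x)$ converges weakly for every $x$. The relaxation term has norm at most $2K/N$.

A collision sphere meets $\partial\Omega$ in a null set unless it is the sphere $\{|v|=R\}$, and in that case the first factor of $\chi$ vanishes. Hence $|v-v_*|\int\chi\,(\phi(v')-\phi(v))\,d\sigma$ is continuous on $\Omega^2$ for continuous $\phi$. The limit therefore solves \eqref{eq:BR}.

(ii) Constants may now depend on $K$, but not on $R$. Let $v,v_*\in\Omega$ with $|v_*|\le R/4$, so that $s=|v|^2+|v_*|^2\le\frac{17}{16}R^2$. The variable $\max\{|v'|^2,|v'_*|^2\}$ is uniform on an interval $[s/2,s']$ with $s'\le s$. It exceeds $R^2$ with probability at most $2/17$. Together with \eqref{eq:arch}, this gives
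\[
|v-v_*|\int\chi\,d\sigma\ge\tfrac78|v-v_*|-4/R .
\]
The set $\{|v_*|>R/4\}$ has mass at most $16K/R^2$. Consequently, on $\Omega$,
\begin{equation}\label{eq:nuR}
\nu_R\ge\tfrac78\nu-C/R .
\end{equation}

We have $Q_R^+\le Q^+$ and $\frac4{k+2}<\frac78$ for $k\ge3$. So \eqref{eq:gain}, \eqref{eq:nuR} and $\nu\ge\rho|v|-1$ give
\[
\frac d{dx}\int\xi|v|^kdf\le-\tfrac3{40}m_{k+1}+Cm_k\le-\tfrac1{20}m_{k+1}+C .
\]
As in the proof of Lemma \ref{lem:mom}, it follows that $G_k\le C_k$ for $k\ge3$. The proof of Corollary \ref{cor:freq} and \eqref{eq:nuR} then bound $\nu_R$ from below on $\{|\xi|\le\frac12\}$, for large $R$. So an estimate of the form \eqref{eq:slab} holds. Since $\mu_0\le K$, the last part of the proof of Theorem \ref{thm:unif} gives uniform bounds on all moments, uniform H\"older continuity, and a convergent subsequence.

If $|v|,|v_*|\le R/2$, then $|v-v_*|\int(1-\chi)\,d\sigma\le4/R$. The remaining pairs have total collision rate at most $C/R$. Hence $\|Q_R(f)-Q(f)\|\le C/R$, and the limit belongs to $\cS$.
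\end{proof}

\subsection{Proof of Theorem \ref{thm:orbit}}
\begin{proof}
We use the following properties of the Conley index \cite{Con,Smo}. A compact set is \emph{isolating} if every complete orbit contained in it lies in its interior. If a compact set is isolating for the flow of a smooth family of vector fields, with the parameter in an interval, then the maximal invariant sets of its slices all have the same index. The empty set has the index of a point. A set consisting of two hyperbolic equilibria has the index of a wedge of two pointed spheres, which is different.

\emph{Step 1: isolation.} On each of the two blocks, the map $\lambda\mapsto(\int\xi\psi_ie^\lambda dv)_i$ is, up to sign, the gradient of a function with positive definite Hessian. So it is a diffeomorphism onto an open set. Choose a basis that begins with $1,\xi,|v|^2$. In these coordinates, \eqref{eq:ode} restricted by \eqref{eq:flux} is a smooth family of vector fields with the parameter $E\in[E_0,2]$. Consider the compact set
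\[
\mathcal N=\{\lambda:\ \text{\eqref{eq:flux} holds with }E\in[E_0,2],\ \ \rho+m_2\le K,\ \ |\lambda|\le C_{R,N}+1\}.
\]
By Lemma \ref{lem:lambda}, a complete orbit in $\mathcal N$ can reach the boundary only where $\rho+m_2=K$. Suppose that this happens for a sequence $R\to\infty$ and, for each of these $R$, for infinitely many $N$. Translate the point of contact to $x=0$. Lemma \ref{lem:limit} then gives an element of $\cS$ with $\rho(0)+m_2(0)=K$, contrary to the choice of $K$. Hence $\mathcal N$ is isolating for large $R$ and $N\ge N(R)$.

\emph{Step 2: equilibria.} The equilibria in $\mathcal N$ are constant admissible solutions $e^\ell$, $\ell\in\cI$, of \eqref{eq:BR}. By Lemmas \ref{lem:limit}(ii) and \ref{lem:H}, as $R\to\infty$ they converge along subsequences to Maxwellians $M$ satisfying \eqref{eq:flux}. Then $\ell\to\log M$, because the moments of $1,\xi,|v|^2$ over a fixed ball in $\{\xi>0\}$ determine $\ell$ continuously. In particular, for large $R$ there is no equilibrium in $\mathcal N$ with $E=2$.

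The fluxes of a Maxwellian have the Jacobian determinant $\rho^2u(3u^2-5\theta)$ with respect to $(\rho,u,\theta)$. It does not vanish at $M_\pm$. Near $\log M_\pm$, the flux map $\ell\mapsto\int_\Omega\xi(1,\xi,|v|^2)e^\ell dv$ converges in $C^1$ as $R\to\infty$. So for large $R$ there are exactly two equilibria in $\mathcal N$ with $E=E_0$. They are close to $M_\pm$, and the flux map is nonsingular at both.

The linearization at either one is $B^1z'=-\mathcal Lz$. The matrix $\mathcal L$ is symmetric, with quadratic form
\[
\frac14\iiint\chi|v-v_*|e^{\ell+\ell_*}|z'+z'_*-z-z_*|^2d\sigma\,dv\,dv_*+\frac1N\min_{\psi\in\cI}\int_\Omega|z-\psi|^2e^\ell dv,
\]
where the primes inside the integral refer to the velocities after the collision. Thus $\mathcal L\ge0$, and its kernel is $\cI$. Suppose that $isB^1z=-\mathcal Lz$, with $s$ real and $z$ a complex vector tangent to the level set of the fluxes. Taking the real part of the scalar product with $z$ shows that $z$ lies in the complexification of $\cI$. The nonsingularity of the flux map then gives $z=0$. So both equilibria are hyperbolic within the level set.

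\emph{Step 3: the orbit.} By Theorem \ref{thm:hyp}, the limit sets of a bounded orbit consist of equilibria. So the maximal invariant set of the slice $E=2$ is empty. By continuation, that of the slice $E=E_0$ cannot consist of the two equilibria alone. It contains a nonconstant orbit, which must join the two equilibria because the Lyapunov function is strictly decreasing. Since $\rho_-<8/5<\rho_+$, for large $R$ a translate of this orbit has $\rho(0)=8/5$.

By Lemma \ref{lem:limit}, the limits of these orbits exist along subsequences and belong to $\cS_{E_0}$. They have $\rho(0)=8/5$, so they are not constant Maxwellians. By Lemma \ref{lem:H} they are shock profiles.
\end{proof}

\section{Proofs in Section \ref{sec:main}}
\label{app:main}

\subsection{Proof of Theorem \ref{thm:main}}
\begin{proof}
(ii) Here $f_i\in\cS_{E_i}$ with $E_i\to1$. Put $\gamma^{(i)}(x)=\int|v-v_0|\,df_i(x)$. As $i\to\infty$, one has $\gamma^{(i)}(-\infty)\to0$ and $\gamma^{(i)}(+\infty)\ge\rho_+-1\to3$. For large $i$, translate $f_i$ so that $0$ is the first point at which $\gamma^{(i)}=\gamma_0$. By Theorem \ref{thm:unif}, a subsequence converges locally uniformly to some $f\in\cS_1$ with $\gamma(0)=\gamma_0\in(0,1)$. The constant $\delta_{v_0}$ has $\gamma=0$, and $M_+$ has $\gamma\ge3$. So Theorem \ref{thm:class} shows that $f$ is an infinitely strong shock profile.

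For uniform convergence it suffices to show that $f_i(x_i)$ tends to $\delta_{v_0}$ whenever $x_i\to-\infty$, and to $M_+$ whenever $x_i\to+\infty$. In the first case, every limit of $f_i(\cdot+x_i)$ has $\gamma\le\gamma_0$ on $\R$. It equals $\delta_{v_0}$ by Lemma \ref{lem:return}(iii).

For the second case we claim that $\gamma^{(i)}>\gamma_1/2$ on $[0,\infty)$ for large $i$. Otherwise, along a subsequence, let $b_i>0$ be the first point with $\gamma^{(i)}(b_i)=\gamma_1/2$. Lemma \ref{lem:return}(iv), applied to $f$, shows that $b_i\to\infty$. A limit of $f_i(\cdot+b_i)$ then has $\gamma\ge\gamma_1/2$ on $(-\infty,0]$ and $\gamma(0)=\gamma_1/2$. No solution listed in Theorem \ref{thm:class} has both properties, and this proves the claim. Hence every limit of $f_i(\cdot+x_i)$ with $x_i\to+\infty$ has $\inf\gamma>0$, and so it equals $M_+$.

(i) Apply (ii) to the profiles of Theorem \ref{thm:orbit}, with $E_0\downarrow1$.

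(iii) Let $f$ be an infinitely strong shock profile. Translate it so that $0$ is the first point at which $\gamma=\gamma_0$; this only changes the constants in \eqref{eq:gbound}. Lemma \ref{lem:near} gives the exponential convergence upstream, and in particular $\alpha(-\infty)=1$. The formula for $\alpha$ follows from \eqref{eq:split}. By Lemma \ref{lem:return}(i) and (iv), $\alpha$ is strictly decreasing, $\alpha(x)\le e^{-\gamma_1x}$ for $x\ge0$, and $f$ is nondegenerate on $[0,\infty)$. Lemma \ref{lem:reg}(b) now gives \eqref{eq:grad} and \eqref{eq:gbound}.

It remains to consider $x\to+\infty$. On $\{|\xi|>\tau,\ |v|<1/\tau\}$, use \eqref{eq:duh} with $|a-x|=x/2$. The first term, and the contribution of $2\alpha Q^+(\delta_{v_0},g)$, tend to zero in total variation. By \eqref{eq:gbound} and \eqref{eq:BD}, the contribution of $Q^+(g,g)$ is bounded in $H^1$, as in the proof of Lemma \ref{lem:H}. The complement of this set has mass at most $C\tau$. Hence the weak convergence to $M_+$ is convergence in total variation.

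(iv) The lower bound is Lemma \ref{lem:return}(ii). H\"older's inequality gives $g(x,B_r)\le Cr^2\|g(x,\cdot)\|_{L^3(B_r)}$. So $\|g(x,\cdot)\|_{L^3(B_r)}$ does not tend to zero with $r$, and $g(x,\cdot)\notin L^p$ for $p\ge3$. For $1\le p<3$, integrability follows from \eqref{eq:gbound}.
\end{proof}

\end{appendices}

\end{document}
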